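\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\IX}{\mathcal{I}X}
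\newcommand{\IXb}{\overline{\mathcal{I}}X}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wl}{\omega_{\log}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{Virasoro constraints in all-genus hybrid theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hybrid model is a phase of the gauged linear sigma model in which a family of singularities varies over a compact base. We prove the Virasoro conjecture for every hybrid model, in all genera and with all narrow and broad insertions, without assuming semisimplicity or convexity. The constraints follow from an identity on the universal curve that holds for an arbitrary gauged linear sigma model with proper critical locus and a good lift, for every value of the stability parameter. The proof extends the method of Liu--Wang \cite{LW} from projective manifolds to Landau--Ginzburg targets, and it obtains each constraint as the residue theorem for one explicit kernel.
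\end{abstract}

\maketitle

\section{Introduction}

Witten's gauged linear sigma model (GLSM) \cite{Witten} attaches a curve-counting theory to a GIT quotient $X$ with a superpotential $W$ and an $R$-charge. In the mathematical form given to it by Fan--Jarvis--Ruan \cite{FJR}, it contains the Gromov--Witten theory of complete intersections at one extreme and quantum singularity theory at the other. Between them lie the hybrid models. The basic example is the negative phase of a nonsingular complete intersection $\{F_1=\cdots=F_N=0\}\subseteq\P(w_1,\dots,w_M)$ of hypersurfaces of degree $d$:
\begin{equation}\label{eq:example}
X=\bigoplus_{i=1}^M\O_{\P(d,\dots,d)}(-w_i),\qquad W=\sum_{j=1}^Np_jF_j(x).
\end{equation}

Most of the known structure of these theories compares one of them with another. Clader and Ross \cite{CR} determined how the genus-zero theory of \eqref{eq:example} depends on the stability parameter $\epsilon$. Clader, Janda, and Ruan \cite{CJR} did the same in all genera. For the quintic, the comparison between the two phases is now also known in all genera \cite{GJR}. It is natural to ask, in addition, which equations a single theory satisfies.

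In Gromov--Witten theory, the predicted answer is the Virasoro conjecture of Eguchi--Hori--Xiong and Katz \cite{EHX,Getzler}. It was proven for semisimple targets by Givental and Teleman \cite{Givental,Teleman} and for curves by Okounkov and Pandharipande \cite{OP}. Recent preprints treat complete intersections \cite{GZZ,OpenAI}, orbifold curves \cite{orbicurves}, and finally all projective manifolds \cite{LW}. Analogous conjectures were formulated for orbifolds by Jiang and Tseng \cite{JT} and for quantum singularity theory by He and Shen \cite{HS}. Our first theorem is the Virasoro conjecture for hybrid models.

\begin{theorem}\label{thm:1}
Let $(X,W)$ be a hybrid model over a smooth projective Deligne--Mumford stack. Its total descendent potential $\mathcal D$, with all narrow and broad insertions, satisfies
\[\mathsf L_m\mathcal D=0\qquad\text{for all }m\geq-1.\]
\end{theorem}

The definitions are in Section~\ref{sec:definitions}. The theorem applies to \eqref{eq:example} with no Calabi--Yau hypothesis and without the condition $w_i|d$. Orbifolds and quasihomogeneous singularities are the extreme cases in which the fiber or the base has dimension zero.

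Theorem~\ref{thm:1} is a consequence of a more general identity, which allows any reductive gauge group, any $\epsilon$, and an $R$-charge that moves the critical locus. To state it, let $\mu$ be the grading operator on the state space, let $\rho$ be multiplication by $c_1(T_X)$, and define polynomials $p_{m,j}$ by
\[\prod_{k=0}^m(x+k+t)=\sum_jp_{m,j}(x)\,t^j.\]
On the universal curve, let $L$ be the pullback of the anticanonical bundle, and put
\begin{equation}\label{eq:Hm}
s=\frac{3-\dim X}{2},\qquad H_m=\prod_{k=0}^m\big(c_1(L)+(s+k)\,c_1(\wl)\big).
\end{equation}
We write $\langle\Phi;H_m\rangle$ for the integral over the universal curve of $H_m$ times a product of insertions $\Phi$. We write $\langle\tau\,\tau'\,\Phi\rangle^{\mathrm{cut}}_{g,\beta}$ for the sum of $\langle\tau\,\tau'\,\Phi\rangle_{g-1,\beta}$ and all of the products $\langle\tau\,\Phi_1\rangle_{g_1,\beta_1}\langle\tau'\,\Phi_2\rangle_{g_2,\beta_2}$ obtained by distributing the genus, degree, and insertions, with Koszul signs.

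\begin{theorem}\label{thm:2}
Fix a hybrid model, or a GLSM with proper critical locus, a good lift, and any stability parameter. For all $g$, $\beta$, and $m\geq0$, and all $\Phi=\tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)$, one has
\begin{align*}
\langle\Phi;H_m\rangle_{g,\beta}
={}&\sum_{i=1}^n\sum_{j=0}^m\Big\langle\cdots\tau_{a_i+m-j}\big(\rho^jp_{m,j}(\mu+a_i+\tfrac12)\gamma_i\big)\cdots\Big\rangle_{g,\beta}\\
&-\frac12\sum_{j+k+l=m-1}\sum_\alpha(-1)^l\Big\langle\tau_k\big(\rho^jp_{m,j}(\mu-l-\tfrac12)\phi_\alpha\big)\,\tau_l(\phi^\alpha)\,\Phi\Big\rangle^{\mathrm{cut}}_{g,\beta},
\end{align*}
where $\sum\phi_\alpha\otimes\phi^\alpha$ is the tensor inverse to the pairing.
\end{theorem}

For a projective manifold with $W=0$, these theorems are due to Liu and Wang \cite{LW}, and we owe our strategy to that paper. From it we take the formulation of the constraints on the universal curve, the computation of virtual integrals by cofactors of the derived tangent complex, the use of the Kodaira--Spencer map of the pair $(C,L)$, and the idea of evaluating one trace both on the universal curve and at the nodes. Our proof does not assume their theorem.

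A superpotential creates three difficulties. The moduli space is no longer proper, the state space is a twisted Hodge cohomology in which the degree of a form is not conserved, and the tangent complex is no longer the pushforward of an $\O$-linear complex on the curve. We handle the first by localizing cofactors with a cosection. For the other two, we twist the tangent complex by the line bundle $\Lambda=\O(w-y)$ of two infinitely near points, and we simultaneously deform the moduli space so that $W$ takes values in $\wl\otimes\Lambda^{-1}$. This is an algebraic form of the left-moving $U(1)$ symmetry of \cite{Witten}. Theorem~\ref{thm:2} then becomes a residue formula, in the spirit of Bott \cite{Bott}, for the kernel \eqref{eq:kernel}. Its three terms come from the zeros of a vector field, the marked points, and the nodes.

We define the correlators, for all targets, by localized cofactors. Proposition~\ref{prop:comparison} shows that they agree with those given by a global Koszul fundamental factorization. This covers the convex hybrid models of \cite{CFGKS,FK}, including \eqref{eq:example}. For other targets, Favero and Kim \cite{FK} use factorizations that are only locally Koszul, and we do not prove the comparison with their invariants in that generality.

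\subsection{Plan of the paper}

Section~\ref{sec:definitions} defines the state space, the moduli space, the correlators, and the operators $\mathsf L_m$. Section~\ref{sec:twist} constructs the twisted moduli space and its twisted tangent complex. In Section~\ref{sec:residues}, we prove a relation on the stack of curves with a line bundle, which involves the target only through its dimension. We integrate that relation in Section~\ref{sec:proofs} to obtain both theorems.

\section{Definitions and set-up}\label{sec:definitions}

We work over $\C$. Fiber products and operations on sheaves are derived, and all signs follow the Koszul rule.

Let $\Gamma$ be a reductive group and let $\chi:\Gamma\to\C^*$ be a surjective character with kernel $G$. Let $V$ be a smooth quasiprojective $\Gamma$-variety, $V^\circ\subseteq V$ an invariant open set, and $W$ a function on $V$ of weight $\chi$. Put
\[\fX=[V/\Gamma],\qquad X=[V^\circ/G].\]
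We assume that the critical locus of $W$ on $X$ is proper, and that we are in one of two situations.

In a \emph{GLSM}, $V$ is a representation and $V^\circ=V^{ss}(\theta)=V^s(\theta)$ for a character $\theta$ of $G$. We fix a stability parameter $\epsilon$ and a good lift, that is, a rational character of $\Gamma$ that extends $\theta$ and has the same semistable locus.

In a \emph{hybrid model}, $V=V^\circ$ is an equivariant vector bundle over a $\Gamma$-variety $U$, and the base $Y=[U/G]$ is a connected proper Deligne--Mumford stack with projective coarse space. There is a central subgroup $\C^*_R\subseteq\Gamma$ on which $\chi$ has weight $d>0$. It acts trivially on $U$ and with weights $dq_i$ on the fibers, where $0<q_i\leq1$. We put $q=\sum q_i$ and $\hat c=\dim X-2q$.

In both cases, $\Gamma/G=\C^*$ acts on the stack $X$. Its generating vector field $R$ satisfies $RW=W$.

\subsection{State space}

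As in \cite{FK}, the state space is
\[\H=\mathbb H^*\big(\IX,(\Omega^\bullet,dW\wedge)\big),\]
with parity given by total degree. The operator that acts on $p$-forms by $p-\mathrm{Lie}_R$ commutes with $dW\wedge$, so we can define
\[\mu=p-\mathrm{Lie}_R+\age-\tfrac12\dim X,\qquad\rho=c_1(T_X)\cup.\]
The operator $\mu$ is diagonalizable, because $p-\mathrm{Lie}_R$ generates an action of $\C^*$.

Let $\iota$ be the inversion of $\IX$ followed by the action of $-1\in\C^*$. Then $\iota^*W=-W$, and
\[(\gamma,\gamma')=\int_{\IX}\gamma\wedge\iota^*\gamma'\]
is a supersymmetric pairing. It is nondegenerate by Serre duality, since the complex is exact away from a proper substack. The operator $\mu$ is skew-adjoint, $\rho$ is self-adjoint, and $[\mu,\rho]=\rho$.

For a hybrid model, let $J=e^{2\pi i/d}\in\C^*_R$. The unit $\one\in\H$ is the class of the zero section $Y$ in the sector of $J$. Its codimension is the number of $q_i$ equal to $1$, and the age of $J$ is the sum of the other $q_i$. Hence $\mu\one=-\frac{\hat c}2\one$.

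In example \eqref{eq:example}, we have $q=\sum w_i/d$ and $\hat c=M+N-1-2q$, and $\rho$ is $N-q$ times the hyperplane class of $\P^{N-1}$.

\subsection{Moduli space}

Let $\fM$ be the smooth stack of $n$-pointed twisted curves of genus $g$. For a family $\pi:\cC\to S$, let $\Delta_i$ be the marking gerbes, of orders $r_i$, and put $\Delta=\sum\Delta_i$. Let $T_\pi$ be the relative tangent complex and put $\Theta=T_\pi(-\Delta)$. Then $T_\fM=R\pi_*\Theta[1]$ and $\det\Theta=\wl^{-1}$. For a map $f:\cC\to\fX$, we write
\[P=f^*\chi,\qquad E=f^*T_{\fX/B\C^*},\qquad L=\det E.\]

Let $\M=\M_{g,n,\beta}$ be the derived stack of stable representable maps $f$ of degree $\beta$ with an isomorphism $P\cong\wl$. For a GLSM, these are the $\epsilon$-stable Landau--Ginzburg quasimaps of \cite{FJR}. For a hybrid model, stability and degree are those of the induced map to the coarse space of $Y$; this corresponds to $\epsilon=\infty$. The derived structure is that of a mapping stack, as in \cite{STV}, so $T_{\M/\fM}=R\pi_*E$.

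The stack $\M$ is quasi-smooth, separated, Deligne--Mumford, and of finite type, and the locus $Z\subseteq\M$ of maps into the critical locus is proper. For a GLSM, this is \cite[Theorem 1.1.1]{FJR}. For a hybrid model, the critical locus lies in $Y$, and $\M$ is affine over the corresponding stack for $Y$. The latter is proper by \cite{AV}, because $[U/\Gamma]$ is a $\mu_d$-gerbe over $[U/(\Gamma/\C_R^*)]\times B\C^*$.

The residue trivializes $P|_{\Delta_i}$, which gives evaluation maps $\ev_i:\M\to\IXb$ to the rigidified inertia stack. We identify the cohomology of $\IXb$ and $\IX$ by pullback. The residue theorem for the section $W\circ f$ of $\wl$ gives a null-homotopy $\varphi$ of the function $\sum\ev_i^*W$ on $\M$.

\subsection{Localized cofactors}

For a perfect complex $F$ on a derived stack, put
\[\Omega(F)=\Sym(F^\vee[-1])=\bigoplus_p{\textstyle\bigwedge^p}F^\vee[-p],\quad K(F)=\Sym(F[1]),\quad\D(F)=\det(F^\vee)[-\rk F].\]
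We call $p$ the weight. The algebra $K(F)$ acts on its graded dual $\Omega(F)$ by contraction.

\begin{lemma}\label{lem:duality}
Let $F$ have amplitude $[0,1]$, and let $I$ be the augmentation ideal of $K(F)$. There is a canonical isomorphism of graded $K(F)$-modules
\[\Omega(F)\cong R\Gamma_I\big(K(F)\otimes\D(F)\big),\]
compatible with base change and direct sums.
\end{lemma}

\begin{proof}
Locally, $F=[F^0\to F^1]$ and $K(F)=\bigwedge^\bullet F^0\otimes\Sym F^1$. The module $\bigwedge^\bullet(F^0)^\vee$ is free over the first factor on its top exterior power. The module $\Sym(F^1)^\vee$ is the top local cohomology of the second factor, twisted by $\det F^1$. This gives the isomorphism locally.

In particular, $\O\otimes_{K(F)}\Omega(F)\cong\D(F)$. This is the Koszul description of the Berezinian \cite{Manin}. It does not depend on the presentation, so it holds on the smooth classical stack of perfect complexes of amplitude $[0,1]$, and hence globally. The graded $K(F)$-linear endomorphisms of $\Omega(F)$ form the complex $\O$. Thus, the local isomorphisms are uniquely determined by this identification, and they glue.
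\end{proof}

Let $T\to F'\to F$ be a triangle in which $T$ has amplitude $[0,1]$. The lemma gives $\Hom_{K(T)}(\O,K(T))=\D(T)^{-1}$, and $\Hom_{K(T)}(\O,\Omega(F'))=\Omega(F)$. Composition therefore defines an $\Omega(F)$-linear map
\begin{equation}\label{eq:fiberint}
{\textstyle\int_T}:\Omega(F')\to\D(T)\otimes\Omega(F),
\end{equation}
which is natural in $F$ and lowers the weight by $\rk T$. For a line bundle $T$, it is contraction. If $F$ also has amplitude $[0,1]$, the presentations above show that it is induced by $K(F')\to K(F)$.

\begin{definition}
A \emph{cosection datum} is a complex $F$ of amplitude $[0,1]$, a map $F\to A$ to a vector bundle with fiber $F_0$, and a map $\sigma:F_0[1]\to\O$. We write $\delta:A\to F_0[1]\to\O$ for the composite and $Z$ for the locus where $\sigma$ vanishes on $H^1(F_0)$.
\end{definition}

The maps $\delta$ and $\sigma$ make $\O$ into modules $\O_\delta$ and $\O_\sigma$ over $\Sym A$ and $K(F_0)$. Define
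\[\Omega(F,\delta)=\Hom_{\Sym A}(\O_\delta,\Omega(F_0))=\D(A)\otimes\O_\delta\otimes_{\Sym A}\Omega(F_0).\]
For $\delta=0$ this is $\Omega(F)$, and for $F=A$ it is $(\bigwedge^\bullet A^\vee,\delta\wedge)$. Composition gives a product $\Omega(F)\otimes\Omega(A,\delta)\to\Omega(F,\delta)$. The \emph{localized cofactor} is the map
\[\cof_F:\Omega(F,\delta)\to\D(A)\otimes\O_\sigma\otimes_{K(F_0)}\Omega(F_0)=R\Gamma_Z\D(F),\]
where the last equality is Lemma~\ref{lem:duality}. It is a coherent analogue of the cosection localization of Kiem--Li \cite{KL}.

\begin{lemma}\label{lem:properties}
The localized cofactor has the following properties.
\begin{enumerate}
\item It is compatible with base change and direct sums.
\item If the datum on $F'$ is pulled back from $F$ in a triangle as in \eqref{eq:fiberint}, then $\cof_{F'}=\cof_F\circ\int_T$.
\item If $F\to A$ factors through a surjection of bundles $A'\to A$, then replacing $A$ by $A'$ changes neither $Z$ nor $\cof_F$.
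\item Let $A\to B$ be a surjection of bundles with kernel $A'$, and let $F'=\fib(F\to B)$. The wedge product $\D(B)\otimes\Omega(F',\delta|_{A'})\to\Omega(F,\delta)$ intertwines $\cof_{F'}$ and $\cof_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{lem:duality}. Part (2) is the transitivity of tensor products along $K(F_0')\to K(F_0)\to\O$. Part (3) is the same statement for the triangle
\[\ker(A'\to A)[-1]\to\fib(F\to A')\to F_0.\]
In part (4), the two data have the same $F_0$ and $\sigma$, and we use $\Sym A'\to\Sym A\to K(F_0)$.
\end{proof}

\subsection{Correlators}

We use Grothendieck duality in the following form; see \cite{GR} and \cite[Appendix A]{LW}. A separated quasi-smooth Deligne--Mumford stack $S$ of finite type and virtual dimension $v$ has dualizing complex $\D(T_S)[2v]$. For a proper closed $Z\subseteq S$, there is a trace
\[\int_S:H^{2v}_Z(S,\D(T_S))\to\C,\]
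which we extend by zero to other degrees. Proper quasi-smooth maps have pushforwards that are compatible with traces, composition, and base change. The class $c_1\in H^2(\Omega(T_S))$ of a line bundle is the differential of its classifying map.

On $\M$, take $F=T_\M$, $A=\bigoplus\ev_i^*T_{\IXb}$, and $\sigma=d\varphi$. Then $\delta=\sum\ev_i^*dW$. At a point $f$, the restriction of $\sigma$ to $H^1(E(-\Delta))$ is Serre dual to $f^*dW$, so the locus $Z$ is the proper one defined above.

\begin{definition}
For $\Phi=\prod\tau_{a_i}(\gamma_i)$, the associated correlator is
\[\langle\Phi\rangle_{g,\beta}=\int_\M\cof\Big(\prod_i\psi_i^{a_i}\ev_i^*\gamma_i\Big),\]
where $\psi_i$ is the cotangent class of the coarse curve. The number $\langle\Phi;H_m\rangle_{g,\beta}$ is defined in the same way on the universal curve, with the pulled-back datum and insertions and the extra factor $H_m$.
\end{definition}

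Suppose that $Y'$ is smooth and that $Y'\to(\IXb)^k$ is a proper map with injective differential on which $\sum W$ vanishes. Its class in $\H^{\otimes k}$ is the pushforward of the determinant of its conormal bundle. By Lemma~\ref{lem:properties}(1) and (4), inserting this class is the same as integrating over $\M\times_{(\IXb)^k}Y'$. We call this the \emph{Gysin property}.

The next proposition is not used in the proofs of the theorems.

\begin{proposition}\label{prop:comparison}
Suppose that $\M$ is the zero locus of a section $\varsigma$ of a bundle $B$ on a smooth separated Deligne--Mumford stack $\mathcal U$ over $\fM$, to which $\ev$ extends as a smooth map. Suppose that $\varphi$ is represented by $\alpha:B\to\O_{\mathcal U}$ with $\alpha(\varsigma)=\sum\ev_i^*W$. Then
\[\langle\Phi\rangle_{g,\beta}=\int_{\mathcal U}\prod_i\psi_i^{a_i}\ev_i^*\gamma_i\wedge\mathrm{td}(B)\,\mathrm{ch}_Z\{-\alpha,\varsigma\},\]
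where $\mathrm{ch}_Z\{-\alpha,\varsigma\}$ is the localized Chern character \cite{FK} of the Koszul factorization.
\end{proposition}

\begin{proof}
Put $b=\rk B$ and $\mathsf w=\alpha(\varsigma)$. By Lemma~\ref{lem:properties}(3), we may take $A=T_{\mathcal U}$, $F_0=B[-1]$, and $\sigma=\alpha$. On classes pulled back from $\mathcal U$, the cofactor is induced by the maps
\[\O_{d\mathsf w}\otimes_{\Sym T_{\mathcal U}}\O\to\O_\alpha\otimes_{\Sym B}\O\to\O_\alpha\otimes_{\Sym B}\Sym B^\vee=R\Gamma_Z\det B[b]\]
on $\M$. Pushing forward to $\mathcal U$ and dualizing gives a class
\[\tau\in\mathbb H^{2b}_Z\big(\mathcal U,(\Omega^\bullet,-d\mathsf w)\big)\]
that computes the correlators.

Both $\tau$ and $\mathrm{td}(B)\mathrm{ch}_Z$ are natural in $(\mathcal U,B,\varsigma,\alpha)$. It therefore suffices to compare them $GL_b$-equivariantly on $\C^b\oplus(\C^b)^\vee$. There, $\mathsf w$ is a nondegenerate quadratic form, so the equivariant twisted Hodge cohomology is free of rank one over $H^*(BGL_b)$, on a generator of degree $2b$. On the subspace $\alpha=0$, both classes restrict to the Thom class of the origin. Hence restriction is injective, and the classes are equal.
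\end{proof}

For convex hybrid models, such presentations are constructed in \cite{CFGKS}, after adding sections of the marking gerbes. In narrow sectors, $\mathrm{td}(B)\mathrm{ch}_Z$ gives the cosection-localized virtual cycle \cite{CLL,KO} used in \cite{CR,CJR}.

\subsection{Virasoro operators}

For a hybrid model, let $\mathbf t=\sum_at_az^a=\sum t_a^\alpha\phi_\alpha z^a$, put $\tilde{\mathbf t}=\mathbf t-z\one$, and define
\[\mathcal D=\exp\sum_{g,n,\beta}\frac{\hbar^{g-1}Q^\beta}{n!}\langle\mathbf t(\psi_1)\cdots\mathbf t(\psi_n)\rangle_{g,\beta}.\]
Let $\partial_a(\gamma)$ be the derivative that inserts $\tau_a(\gamma)$, taken to be zero for $a<0$. For $m\geq-1$, set
\begin{align*}
\mathsf L_m={}&\sum_{a,\alpha}\sum_{j=0}^{m+1}\tilde t_a^\alpha\,\partial_{a+m-j}\big(\rho^jp_{m,j}(\mu+a+\tfrac12)\phi_\alpha\big)
+\frac{(\rho^{m+1}t_0,t_0)}{2\hbar}+\frac{\delta_{m,0}}4\str\big(\tfrac14-\mu^2\big)\\
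&-\frac\hbar2\sum_{j+k+l=m-1}\sum_\alpha(-1)^l\,\partial_k\big(\rho^jp_{m,j}(\mu-l-\tfrac12)\phi_\alpha\big)\,\partial_l(\phi^\alpha).
\end{align*}
These are the usual operators attached to $(\H,\mu,\rho,\one)$. The relation $[\mathsf L_1,\mathsf L_{-1}]=2\mathsf L_0$ is a formal consequence of the properties of $\mu$ and $\rho$ listed above \cite[Section 2]{Getzler}.

\section{Twisting framework}\label{sec:twist}

Fix $m\geq0$. We call a point of a curve \emph{ordinary} if it is neither a marking nor a node.

\subsection{Two infinitely near points}\label{sec:points}

Let $\fB$ be the neighborhood of order $m+1$ of the logarithmic diagonal of the universal curve $\mathfrak C\to\fM$. That is, if a derivation $\partial$ generates $\wl^{-1}$ locally, then
\[\fB=\mathfrak C\times\Spec\C[h]/(h^{m+2}),\]
and the curve over $\fB$ has two points $y$ and $w=\exp(h\partial)y$. The stack $\fB$ is a local complete intersection.

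Let $z$ be a coordinate on the coarse curve, and write $y,w$ also for its values at these points. Near a marking $z=0$, we have $w=uy$ with $(u-1)^{m+2}=0$. Near a node with coarse coordinates $z_\pm$, we have $w_\pm=u^{\pm1}y_\pm$.

Let $\Lambda$ be the pullback of $\O(w-y)$ from the coarse curve. It has frame $1$ away from $y$, and frame
\[e=\frac{z-y}{z-w}\]
near $y$. At a node, the equation $z_+z_-=y_+y_-$ gives
\begin{equation}\label{eq:enode}
e_-:=\frac{z_--y_-}{z_--w_-}=u\,\frac{z_+-y_+}{z_+-w_+}=:u\,e_+.
\end{equation}
Thus, $e=e_+$ is a unit on the complement of the section $y$, and it extends $\Lambda$ as a line bundle over the locus where $y$ is a node. The extension is unique by Hartogs's theorem.

The frame $1$ of $\Lambda|_{\Delta_i}$, defined when $y\notin\Delta_i$, extends to a frame $t_i$ on all of $\fB$. Indeed, $e(0)=u^{-1}$, so $t_i=ue$. Similarly, $t=ue_+$ is the frame of $\Lambda$ at a node obtained as the limit of $1$ when $y$ approaches the node along the $+$ branch.

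When $y\in\Delta_i$, the bundle $\Lambda$ is canonically trivial, with $e=1$ and $t_i=u$. When $y$ is a node, the pullback of $\Lambda$ to the normalization at $y$ is canonically trivial, with
\begin{equation}\label{eq:frames}
(e_+,t)=(1,u)\text{ on the $+$ branch},\qquad(e_+,t)=(u^{-1},1)\text{ on the $-$ branch}.
\end{equation}

\subsection{Determinants}

For a line bundle $L$ on the curve over a $\fB$-stack, put
\[\lambda=w^*(L\otimes\wl)\otimes y^*(L\otimes\wl)^{-1}\otimes w^*\Lambda^{\dim X-1},\qquad\cE=\lambda\otimes\omega_{\fB/\fM}.\]
Near a marking or node, let $\mathbf c$ be the frame of $\lambda$ given by $e$, by $dz/z$, and by a frame of $L$ on the orbifold chart that is an eigenvector for the isotropy group. At a node, we use $z=z_+$.

For a perfect complex $Q$ on the curve, put
\[\lambda(Q)=\det R\pi_*(Q\otimes\Lambda)\otimes(\det R\pi_*Q)^{-1}.\]

\begin{lemma}\label{lem:det}
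There is a canonical isomorphism $\lambda(E)\otimes\lambda(\Theta)^{-1}\cong\lambda$, which is the identity at $h=0$. When $y$ is a marking, the trivialization of $\Lambda$ induces the frame $u^{\age}\mathbf c$. When $y$ is a node, the trivialization on the normalization, together with the frame $t$ at the node, induces the frame $u^{\age}\mathbf c$. Here, $\age$ is the age of $E$ at the marking or on the $+$ branch.
\end{lemma}

\begin{proof}
The complex $E$ has two locally free terms, so we may work with a universal vector bundle $Q$, over a stack that is smooth over $\fB$. For ordinary $y$, the inclusions $Q\supseteq Q(-y)\subseteq Q(w-y)$ give
\begin{equation}\label{eq:lambdaQ}
\lambda(Q)=w^*\det Q\otimes(y^*\det Q)^{-1}\otimes w^*\Lambda^{\rk Q}.
\end{equation}
Near a marking, the same formula applies to the pushforward of $Q$ to the coarse curve. If $\ell$ is a frame of $\det Q$, then the determinant of this pushforward has frame $z^{\age Q}\ell$. Its ratio at $w$ and $y$ is $u^{\age Q}\ell(w)/\ell(y)$. Hence \eqref{eq:lambdaQ} extends over the markings with the stated value.

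The locus where $y$ is a node has codimension two, so \eqref{eq:lambdaQ} extends over it too. To find its value there, let $y$ approach the node along the $+$ branch. The normalization sequence expresses $\lambda(Q)$ as the corresponding line for the normalized curve, times a power of the fiber of $\Lambda$ at the node. In \eqref{eq:lambdaQ}, this fiber is trivialized by $1=t$, and the other factor is given by the case of a marking.

The same argument applies to $\Theta$ over $\fB$. It is a line bundle away from the nodes, and its counterpart on the normalization has age zero.
\end{proof}

\subsection{The twisted tangent complex}

Let $f:\cC\to\fX$ be a family of maps with $P\cong\wl\otimes\Lambda^{-1}$. View $f$ as an equivariant map $\tilde f$ from the $\C^*$-torsor of $P$ to $[V/G]$. The functions and relative one-forms of weight one on this torsor are the sections of $P$ and of the first jet complex $J^1P$. Define
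\begin{equation}\label{eq:F0}
\cK=\fib\Big(P\oplus(E^\vee\otimes P)\xrightarrow{(d,\,-\tilde f^*)}J^1P\Big),\qquad F_0^\vee[-1]=R\pi_*\cK.
\end{equation}
The map $d$ is linear over the base, and it splits $J^1P\to P$. Thus, $\cK$ is an extension of $E^\vee\otimes P$ by $\LL_\pi\otimes P[-1]$. The chain rule gives a section
\[\sigma=(\tilde f^*W,\ \tilde f^*dW)\]
of $\cK$. This is the reason for twisting $P$ along with the tangent complex.

Put $A=\bigoplus_i\pi_*(E\otimes\Lambda|_{\Delta_i})$. Restriction to the markings maps $F_0^\vee[-1]$ to $A^\vee$, and we let $F^\vee[-1]$ be the fiber. Equivalently, $F^\vee[-1]$ is given by \eqref{eq:F0} with logarithmic one-forms and with every term twisted by $\O(-\Delta)$. Serre duality gives a triangle
\begin{equation}\label{eq:Ftriangle}
R\pi_*(E\otimes\Lambda)\to F\to R\pi_*(\Theta\otimes\Lambda)[1].
\end{equation}

Let $\cA$ be the Atiyah complex of $L$, an extension of $\Theta$ by $\O$, and put
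\[\cG=R\pi_*(\cA\otimes\Lambda).\]
Omitting the summand $P$ in \eqref{eq:F0}, and then differentiating the map $\fX\to B\C^*$ that classifies $L$, we obtain
\begin{equation}\label{eq:KS}
F\to R\pi_*\big(\cone(\Theta\to f^*T_\fX)\otimes\Lambda\big)\to\cG[1].
\end{equation}

\begin{lemma}\label{lem:untwisted}
On $\M$, with $\Lambda=\O$, we have $(F,\sigma)\cong(T_\M,d\varphi)$, and \eqref{eq:KS} is the Kodaira--Spencer map of $(\cC,L)$.
\end{lemma}

\begin{proof}
The middle term of \eqref{eq:KS} is the tangent complex of the stack of all maps to $\fX$. This stack maps to the Picard stack $\mathfrak{Pic}$ by $P$, and $\M$ is open in its pullback along the section $\wl:\fM\to\mathfrak{Pic}$. We must show that the conormal map of this section is the map $d:R\pi_*\omega\to\LL_{\mathfrak{Pic}}$ appearing in the logarithmic form of \eqref{eq:F0}.

Since $d$ splits $\LL_{\mathfrak{Pic}}\to\LL_{\mathfrak{Pic}/\fM}$, it suffices to show that the composite $R\pi_*\omega\to\LL_{\mathfrak{Pic}}\to\LL_\fM$ is null. On the total space of $R\pi_*\omega$, the trace $R\pi_*\omega\to\O[-1]$ is a function of degree $-1$. Its differential relative to $\fM$ is $1\in R\pi_*\O$. The obstruction to lifting $1$ to an absolute one-form is exactly the above composite, evaluated on the tautological section. The absolute differential of the trace is such a lift, and it provides the null-homotopy.

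Both $\sigma$ and $d\varphi$ are pulled back along $W:\fX\to[\mathbb A^1/\C^*]$, so we may compare them for that target. For $n=0$, they agree by the choice of null-homotopy. For $n>0$, both have weight one and relative component $1$. Their difference then lies in $\Hom(\pi_*\wl,\LL_\fM[-1])$, which vanishes because $\fM$ is smooth.
\end{proof}

\begin{lemma}\label{lem:normalization}
Suppose that the family has a distinguished node with ordered branches and smoothing line $N$. Let
\[\varepsilon:F\to R\pi_*(\Theta\otimes\Lambda)[1]\to N\otimes\Lambda|_{\mathrm{node}}\]
be the natural map. Let $(\widetilde F\to A\oplus A_+\oplus A_-,\tilde\sigma)$ be the datum of the normalization $\nu$ at this node. Then $\fib(\varepsilon)$ is the preimage in $\widetilde F$ of the diagonal of $A_+\oplus A_-$, and $\sigma$ restricts to $\tilde\sigma$.
\end{lemma}

\begin{proof}
Pullback gives a map $\cK\to\nu_*\widetilde\cK$ that takes $\sigma$ to $\tilde\sigma$. Passing to $\fib(\varepsilon)$ is dual to dividing $J^1P$ by its torsion $N^\vee\otimes P$ at the node. After this, the three terms of \eqref{eq:F0} map to their counterparts on the normalization with cones $P$, $E^\vee\otimes P$, and $P$, restricted to the node. Each map to a cone is the difference of the values on the two branches. The two copies of $P$ cancel, and the dual of what remains is the assertion.
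\end{proof}

\subsection{The twisted moduli space}

Let $\cN\to\fB$ be the derived stack of maps $f$ with $P\cong\wl\otimes\Lambda^{-1}$ whose reduction modulo $h$ is a point of $\M$. It is a nilpotent thickening of the universal curve of $\M$, with $T_{\cN/\fB}=R\pi_*E$. By Lemma~\ref{lem:untwisted}, $(F\to A,\sigma)$ is a cosection datum on $\cN$, and its degeneracy locus is the universal curve over $Z$, which is proper.

By \eqref{eq:Ftriangle} and Lemma~\ref{lem:det},
\[\det\LL_\cN=\det F^\vee\otimes\cE.\]
We can therefore apply $\int_\cN\cof_F$ to any class in $H^*(\cN,\cE\otimes\Omega(F,\delta))$.

The insertions extend to $\cN$. The frame $t_i$ and the residue trivialize $P|_{\Delta_i}$. This gives maps $\ev_i:\cN\to\IXb$ with $A=\bigoplus\ev_i^*T_{\IXb}$ and $\delta=\sum\ev_i^*dW$. We define $\psi_i\in H^2(\Omega(F))$ as the composite
\[F\to\pi_*(\Theta\otimes\Lambda|_{\Delta_i})[1]=\O[1],\]
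using the frame $z\partial_z\otimes t_i$. Thus, $\Phi$ defines a class in $H^*(\cN,\Omega(F,\delta))$.

Multiplying the frame $t_i$ by $u$ multiplies $\psi_i$ by $u^{-1}$. It also composes $\ev_i$ with the $\C^*$-action and rescales $p$-forms by $u^{-p}$, in such a way that $\delta$ is unchanged. Its effect on an insertion is therefore
\begin{equation}\label{eq:rescale}
\tau_a(\gamma)\longmapsto\tau_a\big(u^{-a-(p-\mathrm{Lie}_R)}\gamma\big).
\end{equation}

\section{Residues on the universal curve}\label{sec:residues}

Let $\fP\to\fB$ be the stack of line bundles $L$ on the curve. It is smooth over $\fB$, and both $\cE$ and $\cG$ are defined on it. Note that $\Sym^m\cG^\vee$ is the weight-$m$ part of $\Omega(\cG[1])$, shifted by $2m$. We describe classes in $H^1(\fP,\cE\otimes\Sym^m\cG^\vee)$ that are pushed forward from three loci.

First, let $j_0:\fP_0\to\fP$ be the locus $h=0$. This is the universal curve over the Picard stack, so there is a triangle $T_\pi\to T_{\fP_0}\to\cG[1]$. Applying \eqref{eq:fiberint} to \eqref{eq:Hm} gives
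\[{\textstyle\int_{T_\pi}}H_m\in H^1(\fP_0,\omega_\pi\otimes\Sym^m\cG^\vee).\]

Second, let $j_i:\fP_i\to\fP$ be the divisor $y\in\Delta_i$. There, the value at the marking of a section of $\cA\otimes\Lambda$ is $e\cdot(a\,z\partial_z+b)$, where $b$ is its action on the fiber of $L$. This defines linear forms $a,b$ on $\cG$.

Third, let $j_\delta:\fP_\delta\to\fP$ be the locus where $y$ is a node, together with an ordering of the branches. Let $r$ be the order of the node. In the frame $e=e_+$, we have the smoothing map $\varepsilon:\cG[1]\to N$. On its fiber, we have linear forms $a_\pm$ and $b$, the coefficients of $z_\pm\partial_{z_\pm}$ and the action on $L$. The product of $\varepsilon$ with a polynomial in these forms is a well-defined class with values in $N\otimes\Sym\cG^\vee$.

Put
\[c_m=\frac{(-1)^{m+1}}{(m+1)!},\qquad\varpi=\frac{u^{1-s}\,du}{(u-1)^{m+2}}\,\mathbf c,\qquad f_m(a)=\sum_{j=0}^m\frac{(-b\log u)^j}{j!}\,a^{m-j}.\]
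Powers and logarithms of $u$ are expanded in the nilpotent element $u-1$.

\begin{proposition}\label{prop:relation}
In $H^1(\fP,\cE\otimes\Sym^m\cG^\vee)$, one has
\[c_m\,j_{0*}\Big({\textstyle\int_{T_\pi}}H_m\Big)-\sum_ij_{i*}\big(r_if_m(a)\,\varpi\big)+\frac12\,j_{\delta*}\Big(r^2\varepsilon\,\frac{f_m(a_+)-f_m(-a_-)}{a_++a_-}\,\varpi\Big)=0.\]
\end{proposition}

We prove this by showing that the left-hand side is the polar part of a meromorphic section of $\cE$ on a space of vector fields.

\subsection{Spaces of vector fields}

Work on a smooth chart of $\fP$. Choose a relative effective divisor $H$ on the curve that avoids $y$, the markings, and the nodes. Take it ample enough that the locally free logarithmic Atiyah bundle, twisted by $\Lambda(H)$, has no $H^1$ on fibers and is generated by its sections away from $H$. Put $\cG_H=R\pi_*(\cA\otimes\Lambda(H))$. There is a natural map $\cG\to\cG_H$.

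The only $H^1$ of $\cG_H$ comes from smoothing the nodes. If $\zeta_1,\dots,\zeta_k$ are the smoothing parameters, then $\cG_H$ is locally the sum of a free module and the complexes $[\O\xrightarrow{\zeta_i}\O]$. Its total space $\cS_H$ is thus cut out of a vector bundle by equations $\zeta_i\nu_i=0$, where the $\nu_i$ are fiber coordinates. It follows that $\cS_H$ is a classical complete intersection, with algebra of functions $\Sym\cG_H^\vee$. It carries a universal section $\xi$ of $\cA\otimes\Lambda$ near $y$. In a coordinate $z$ and a frame $\ell$ of $L$, we write $\xi$ as a differential operator on $L$:
\[\xi=e\cdot\big(v(z)\partial_z+b(z)\big).\]

Let $\cZ_H\subseteq\cS_H$ be the locus where $h=0$ and the vector field vanishes at $y$. More precisely, it is the total space of $\fib(\cG_H\to y^*T_\pi)$ over $\fP_0$. This complex has amplitude $[0,1]$, and $\cZ_H$ contains no component of $\cS_H$. Hence $\cZ_H$ is also a classical complete intersection, of codimension one. Its generic points are of three types:
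\begin{enumerate}
\item $y$ is ordinary and $v(y)=0$;
\item $y$ is a marking and $a\neq0$;
\item $y$ is a node and $a_+a_-(a_++a_-)\neq0$.
\end{enumerate}
Near a node, let $x_\pm$ be the orbifold coordinates of $y$, so that $y_\pm=x_\pm^r$. The corresponding equation of $\cS_H$ is $x_+x_-\nu=0$, where $\nu=(a_++a_-)/r$ on the nodal curve. At a point of type (3), therefore, $\cS_H$ has two branches, on which $y$ moves along the two branches of the node.

Since $\cS_H$ is Cohen--Macaulay, we have $H^0_{\cZ_H}(\cE)=0$, and an element of $H^1_{\cZ_H}(\cE)$ is determined by its polar parts at these generic points. Suppose that a section is regular on both branches at a point of type (3). Its polar part is then measured by its \emph{jump}: the coefficient of $dy_+/y_+$ on the $+$ branch minus the coefficient on the $-$ branch, evaluated at the node.

We will use the following gluing principle. The allowed divisors $H$ exist locally and form a filtered set. Consequently, sections of sheaves on the $\cS_H$ or $\cZ_H$ that are compatible with changing the chart and enlarging $H$ descend to global classes formed with $\cG$. The same holds for elements of $H^1_{\cZ_H}$, and for their trivializations by sections on the complement of $\cZ_H$. In each case we are in the lowest nonzero cohomological degree, so no higher compatibilities arise.

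\begin{lemma}\label{lem:polar}
The three classes of Proposition~\ref{prop:relation} lift to $H^1_{\cZ_H}(\cS_H,\cE)$, compatibly with $H$. Their polar parts are computed as follows.
\begin{enumerate}
\item The class $j_{0*}\int_{T_\pi}H_m$ has polar part
\[H_m(\xi)\,\frac{dy}{v(y)}\,\frac{dw}{w-y},\]
where $H_m(\xi)$ is obtained by replacing $c_1(L)$ and $c_1(\wl)$ with the scalars by which $\xi$ acts on the fibers at $y$.
\item For a polynomial $g(a,b)$, the class $j_{i*}(r_ig\varpi)$ has polar part $-g\varpi\,dy/y$.
\item For a polynomial $g(a_\pm,b)$ and one ordering of the branches, the class $j_{\delta*}(r^2\varepsilon g\varpi)$ is regular on each branch and has jump $(a_++a_-)g\varpi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The actions of $\xi$ on $y^*L$ and $y^*\wl$ are functions on $\cZ_H$, so they descend to classes in $H^1(\fP_0,\LL_{\fP_0})$. Away from the nodes, these are the first Chern classes, by the \v Cech description of the Kodaira--Spencer map. (We fix the overall sign of $\xi$ accordingly.) The nodal locus has codimension two in the smooth stack $\fP_0$, so restriction to its complement is injective on $H^1$. Hence they are the first Chern classes everywhere.

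For $\cG_H$, the map \eqref{eq:fiberint} is a map of modules $\O_{\cZ_H}\to\omega_\pi[1]$ on $\cS_H|_{h=0}$, of weight $-1$. Where $\pi$ is smooth, it is the boundary map of the Koszul complex of $v(y)$, so the image of $1$ has polar part $dy/v(y)$. The two can differ only by a class supported over the nodal locus of $\fP_0$. Such a class lies in the local cohomology of $\Sym\cG_H^\vee$ along that locus, which has no part of weight $-1$. This proves (1).

The forms $a$, $a_\pm$, $b$, and $\varepsilon$ factor through $\cG_H$, which gives the other two lifts. Pushforward along the divisor $x=0$, where $y=x^{r_i}$, multiplies by the local cohomology class $dx/x=dy/(r_iy)$. At a node, $\varepsilon$ is the Koszul generator with differential $x_+x_-\nu$, and pushforward multiplies it by the \v Cech class $1/(x_+x_-)$. The result is homologous to the section that equals $\nu\,dx_+/x_+$ on one branch and zero on the other. This gives (2) and (3) up to signs independent of $h$.

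To fix the signs relative to (1), put $h=0$. The two pushforwards are then the images under $\int_{T_\pi}$ of the classes of $\Delta_i$ and of the node. By the self-intersection formula, these classes restrict to $-a/r_i$ and $a_+a_-/r^2$. Now $-a\,dy/v(y)$ has polar part $-dy/y$, and $a_+a_-\,dy/v(y)$ has jump $a_-+a_+$, as required.
\end{proof}

\subsection{The kernel}

On the complement of $\cZ_H$, the point $y$ is ordinary and $v(y)\neq0$. The coordinate $z$ and the frame $\ell$ give a frame
\[\mathbf b=\frac{(\ell\,dz)(w)}{(\ell\,dz)(y)}\;e(w)^{\dim X-1}\;\frac{dy\,dw}{(w-y)^{m+2}}\]
of $\cE$, where $e(w)$ denotes the frame $w^*e$ of $w^*\Lambda$. Define
\begin{equation}\label{eq:kernel}
\kappa=v(y)^m\left(\frac{v(y)}{v(w)}\right)^{s}\exp\left(-\int_y^w\frac{b(z)}{v(z)}\,dz\right)\mathbf b.
\end{equation}
This is a finite sum, since $w-y$ is nilpotent, and it has weight $m$ in $\xi$.

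\begin{lemma}
The section $\kappa$ does not depend on $z$ or $\ell$.
\end{lemma}

\begin{proof}
The exponential times $\ell(w)/\ell(y)$ is parallel transport for the connection whose flat sections are killed by $\xi$, so it is intrinsic. Let $\tilde z=g(z)$ be another coordinate, and put $k=(g(w)-g(y))/(w-y)$. The unit $\tilde e/e$ has the values $g'(y)/k$ at $y$ and $k/g'(w)$ at $w$. Hence
\[\tilde v(y)=k\,v(y),\qquad\tilde v(w)=g'(w)^2k^{-1}v(w),\]
and the first two factors of \eqref{eq:kernel} are multiplied by $k^{m+2s}g'(w)^{-2s}$. The frame $\mathbf b$ is multiplied by
\[g'(w)^2\big(k/g'(w)\big)^{\dim X-1}k^{-m-2}=k^{-m-2s}g'(w)^{2s}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
The sections $\kappa$ are compatible with the chart and with $H$. By the gluing principle, it suffices to show that the polar part of $\kappa$ is the lift of the left-hand side given by Lemma~\ref{lem:polar}. We check the three types of points.

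\emph{Ordinary points.} Substitute $z=y+v(y)\tau$. Then $v(z)/v(y)$ and $b(z)$ are power series in $\tau$ whose coefficients are regular on $\cS_H$, and the first has constant term $1$. Modulo $v(y)$, they reduce to $1+v'(y)\tau$ and $b(y)$. Therefore
\[\kappa=\sum_{k=0}^{m+1}C_k\,v(y)^{m-k}(w-y)^k\,\mathbf b,\]
where the $C_k$ are regular and
\[\sum_kC_k\tau^k\equiv\big(1+v'(y)\tau\big)^{-s-b(y)/v'(y)}\pmod{v(y)}.\]
Only the term $k=m+1$ has a pole, and
\[C_{m+1}\equiv c_m\prod_{k=0}^m\big(b(y)+(s+k)v'(y)\big)=c_mH_m(\xi).\]
This agrees with the first term of the relation.

\emph{Marked points.} Write $v(z)=a(z)z$ and $w=uy$. Then
\[\mathbf b=u\,y^{-m}\,\frac{dy}y\,\frac{du}{(u-1)^{m+2}}\,\mathbf c,\]
so that
\begin{equation}\label{eq:kernelmarking}
\kappa=a(y)^m\left(\frac{a(y)}{a(uy)}\right)^s\exp\left(-\int_y^{uy}\frac{b(z)}{a(z)}\frac{dz}z\right)\frac{dy}y\,\varpi.
\end{equation}
The pole is simple, and the coefficient of $\varpi\,dy/y$ at $y=0$ is
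\begin{equation}\label{eq:split}
a^mu^{-b/a}=f_m(a)+c_m\frac{b^{m+1}}{a}(u-1)^{m+1}.
\end{equation}
At a marking, $\xi$ acts trivially on the fiber of $\wl$, so $H_m(\xi)=b^{m+1}$. The last summand of \eqref{eq:split} is therefore the polar part of the first term of the relation, and $f_m(a)$ is that of the second.

\emph{Nodes.} Formula \eqref{eq:kernelmarking} holds on each branch, and now $dy_+/y_+=-dy_-/y_-$ is a frame of $\omega_\pi$. Thus, $\kappa$ is regular on each branch. On the $+$ branch, its value is $a_+^mu^{-b/a_+}\varpi\,dy_+/y_+$.

On the $-$ branch, we must replace $u$ by $u^{-1}$ and $e_+$ by $e_-=ue_+$, by \eqref{eq:enode}. This replaces $(a_-,b)$ by $(a_-/u,b/u)$ and $\mathbf c$ by $u^{\dim X-1}\mathbf c=u^{2-2s}\mathbf c$. The value is
\[\Big(\frac{a_-}u\Big)^mu^{b/a_-}\,\frac{dy_-}{y_-}\,\frac{u^{s-1}\,d(u^{-1})}{(u^{-1}-1)^{m+2}}\,u^{2-2s}\mathbf c=(-a_-)^mu^{b/a_-}\,\frac{dy_+}{y_+}\,\varpi.\]
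Apply \eqref{eq:split} with $a=a_+$ and with $a=-a_-$. The last summands again give the first term of the relation. The remaining jump is $(f_m(a_+)-f_m(-a_-))\varpi$. By Lemma~\ref{lem:polar}(3), each of the two orderings of the branches accounts for half of this jump in the third term.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:2}}

Pull back Proposition~\ref{prop:relation} along $\cN\to\fP$ and \eqref{eq:KS}, multiply by $\Phi$, and apply $\int_\cN\cof_F$. By base change and the projection formula, each term becomes an integral over the corresponding locus in $\cN$. We will use the identity
\begin{equation}\label{eq:residue}
\Res_{u=1}\ u^{-x}\,\frac{(-\log u)^j}{j!}\,\frac{du}{(u-1)^{m+2}}=[t^j]\binom{-x-t}{m+1}=c_m\,p_{m,j}(x).
\end{equation}

The locus $h=0$ is the universal curve of $\M$. By Lemmas~\ref{lem:untwisted} and \ref{lem:properties}(2), the first term contributes
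\[c_m\langle\Phi;H_m\rangle_{g,\beta}.\]

On the locus $y\in\Delta_i$, the bundle $\Lambda$ is trivial. This locus is therefore $\Delta_i\times\Spec\C[u]/(u-1)^{m+2}$, and $F$ is the pullback of $T_\M$. The gerbe $\Delta_i$ has degree $1/r_i$ over $\M$, and we have $a=\psi_i$ and $b=\ev_i^*c_1(T_X)$.

There are three sources of powers of $u$. The form $\varpi$ contains $u^{1-s}$. By Lemma~\ref{lem:det}, $\mathbf c$ is $u^{-\age}$ times the untwisted frame. Finally, $t_i=u$, so the $i$th insertion is rescaled as in \eqref{eq:rescale}. The product of these factors is
\[u^{1-s-\age-a_i-(p-\mathrm{Lie}_R)}=u^{-(\mu+a_i+1/2)}.\]
By \eqref{eq:residue}, the $i$th marking contributes
\[-c_m\sum_{j=0}^m\Big\langle\cdots\tau_{a_i+m-j}\big(\rho^jp_{m,j}(\mu+a_i+\tfrac12)\gamma_i\big)\cdots\Big\rangle_{g,\beta}.\]

On the nodal locus, $\Lambda$ is trivial on the normalization. The normalized map is thus a point of the untwisted stack $\widetilde\M$, the disjoint union of $\M_{g-1,n+2,\beta}$ and the products indexed by ordered splittings. If we evaluate on both branches using the frame $t$, the two values differ by $\iota$, because the residues on the two branches are opposite. By the gluing of twisted curves \cite[Section 5]{AGV}, the nodal locus is the fiber product of $\widetilde\M\times\Spec\C[u]/(u-1)^{m+2}$ with
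\[(\mathrm{id},\iota):\IX\to\IXb\times\IXb.\]
The class of this map is $r^{-2}\sum\phi_\alpha\otimes\phi^\alpha$, since $\IX\to\IXb$ has degree $1/r$.

Write $\varepsilon$ in the frame $t=ue_+$; this produces a factor of $u$. By Lemma~\ref{lem:properties}(3) and (4), multiplication by $\varepsilon$ replaces $F$ with $\fib(\varepsilon)$. By Lemma~\ref{lem:normalization} and the same two properties, the resulting integral is the integral over $\widetilde\M$ with the class of $(\mathrm{id},\iota)$ inserted in the frame $t$. The frame of $\lambda$ used in these two steps is $u^{\age}\mathbf c$, by Lemma~\ref{lem:det}. At $u=1$, all of these identifications are the untwisted ones.

By \eqref{eq:frames} and \eqref{eq:rescale}, the insertion on the $+$ branch is rescaled by $u^{-(p-\mathrm{Lie}_R)}$ and the insertion on the $-$ branch is unchanged. Moreover,
\[a_+=\psi_+,\qquad a_-=u\psi_-,\qquad b=\ev_+^*c_1(T_X),\]
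so that
\[\frac{f_m(a_+)-f_m(-a_-)}{a_++a_-}=\sum_{j+k+l=m-1}(-1)^lu^l\,\frac{(-b\log u)^j}{j!}\,\psi_+^k\psi_-^l.\]
The total power of $u$ acting on $\phi_\alpha$ is
\[u^{1-s}\cdot u\cdot u^l\cdot u^{-\age-(p-\mathrm{Lie}_R)}=u^{-(\mu-l-1/2)}.\]
The factors $r^2$ and $r^{-2}$ cancel. By \eqref{eq:residue} and Lemma~\ref{lem:properties}(1), the nodes contribute
\[\frac{c_m}2\sum_{j+k+l=m-1}\sum_\alpha(-1)^l\Big\langle\tau_k\big(\rho^jp_{m,j}(\mu-l-\tfrac12)\phi_\alpha\big)\,\tau_l(\phi^\alpha)\,\Phi\Big\rangle^{\mathrm{cut}}_{g,\beta}.\]
The three contributions sum to zero, and dividing by $c_m$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:1}}

Let $(X,W)$ be a hybrid model. It remains to express the left-hand side of Theorem~\ref{thm:2} by descendents of the unit. Put $H_{-1}=1$.

\begin{lemma}\label{lem:unit}
Suppose that $\beta\neq0$ or $2g-2+n>0$. For $m\geq-1$, one has
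\[\sum_{j=0}^{m+1}p_{m,j}\big(\tfrac{3-\hat c}2\big)\big\langle\tau_{m+1-j}(\rho^j\one)\,\Phi\big\rangle_{g,\beta}=\langle\Phi;H_m\rangle_{g,\beta}+\sum_i\big\langle\cdots\tau_{a_i-1}(\rho^{m+1}\gamma_i)\cdots\big\rangle_{g,\beta}.\]
Furthermore, $\langle\tau_0(\rho^j\one)\tau_0(\gamma)\tau_0(\gamma')\rangle_{0,0}=(\rho^j\gamma,\gamma')$.
\end{lemma}

\begin{proof}
By the Gysin property, inserting $\one$ means integrating over the derived locus $\M^+\subseteq\M_{g,n+1,\beta}$ where the last marking maps to the zero section in the sector of $J$.

We claim that $\M^+$ is the universal curve $\cC$ of $\M$. Given a point of $\cC$, mark it, inserting a rational component if it is not ordinary. Take a $d$th root of the new marking, and twist the $\Gamma$-bundle by $\O(\Delta_{n+1})$ through $\C^*_R$. This multiplies a fiber coordinate of weight $q_i$ by $z^{q_i}$. Since $0<q_i\leq1$, the sections obtained are exactly those in the sector of $J$ that vanish at the new marking. The resulting map $\cC\to\M^+$ is thus an isomorphism on classical truncations, as in \cite[Section 8.1]{AGV}. It also identifies the tangent complexes relative to the stack of $(n+1)$-pointed curves, both being $R\pi_*E$. Hence it is an isomorphism. It preserves $W\circ f$, and therefore $\varphi$.

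On $\cC$, we have $\psi_{n+1}=c_1(\wl)$ and
\[\psi_i^a=\pi^*\psi_i^a+r_i[\Delta_i]\,\pi^*\psi_i^{a-1}.\]
The group $\C^*_R$ acts on $\det T_X|_Y$ with weight $dq$. So a power of $\det T_{\fX/B\C^*}\otimes\chi^{-q}$ descends to the coarse space of $Y$, and
\[c_1(L)=\ev_{n+1}^*c_1(T_X)+q\,c_1(\wl).\]
As $s+q=(3-\hat c)/2$, the sum inserted at the last marking is $H_m$. Its restriction to $\Delta_i$ is $\ev_i^*c_1(T_X)^{m+1}$, and the first formula follows.

For $(g,n,\beta)=(0,2,0)$, the same twist identifies $\M^+$ with the stack of degree-zero twisted maps to $X$ from a three-pointed line whose last marking is untwisted. This is the smooth stack $\IX$, with evaluation maps $(\mathrm{id},\iota)$. There, the cofactor is the projection to forms of top degree, which gives the second formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $m\neq0$, and consider the coefficient of $\mathcal D^{-1}\mathsf L_m\mathcal D$ indexed by $g$, $\beta$, and $\Phi$. The shift $\tilde{\mathbf t}=\mathbf t-z\one$ contributes the negative of the left-hand side in Lemma~\ref{lem:unit}, because $(\mu+\frac32)\one=\frac{3-\hat c}2\one$.

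Suppose first that $\beta\neq0$ or $2g-2+n>0$. The last sum in Lemma~\ref{lem:unit} cancels the remaining linear terms of $\mathsf L_m$ with $j=m+1$. For $m\geq1$, what is left vanishes by Theorem~\ref{thm:2}. For $m=-1$, what is left is $-\langle\Phi;1\rangle$, which vanishes because $\int_{T_\pi}1=0$.

Now suppose that $\beta=0$ and $2g-2+n\leq0$. In genus zero, only $n=2$ can contribute. The psi classes vanish on $\M_{0,3,0}$, and the second formula of Lemma~\ref{lem:unit} cancels the term $(\rho^{m+1}t_0,t_0)/2\hbar$. In genus one, we have $n=0$, and the coefficient is a linear combination of the numbers $\langle\tau_k(\rho^j\one)\rangle_{1,0}$ with $k+j=m+1$. The class $H_0$ has degree $(3-\hat c)/2$ on the fibers over $\M_{1,1,0}$. Thus, the case $m=0$ of Theorem~\ref{thm:2} gives
\[(k+j-1)\,\langle\tau_k(\rho^j\one)\rangle_{1,0}=0,\]
and these numbers vanish.

We have shown that $\mathsf L_m\mathcal D=0$ for $m\neq0$. Finally, $2\mathsf L_0\mathcal D=[\mathsf L_1,\mathsf L_{-1}]\mathcal D=0$.
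\end{proof}

\begin{remark}
The constant term of $\mathsf L_0\mathcal D=0$ is a Libgober--Wood formula for hybrid models:
\[\frac{3-\hat c}2\,\langle\tau_1(\one)\rangle_{1,0}+\langle\tau_0(\rho\one)\rangle_{1,0}=\frac14\str\Big(\frac14-\mu^2\Big).\]
For $W=x^d$ on $[\C/\mu_d]$, the known value $\langle\tau_1(\one)\rangle_{1,0}=(d-1)/24$ makes both sides equal to $(d^2-1)/(24d)$.
\end{remark}

\end{document}
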